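\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Higher rank lattices, Finsler metrics and weakly modular graphs}
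\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{0.85\textwidth}
\textsc{Abstract.} We prove a rigidity theorem for combinatorial non-positive curvature. Suppose that a lattice in a simple algebraic group of higher rank, over a local field of characteristic different from $2$, acts geometrically on a weakly modular graph, on an injective metric space, or on a graph with the falsification by fellow traveller property. We show that, up to an additive constant, this space is isometric to the symmetric space or the building of the ambient group, endowed with an invariant polyhedral Finsler metric. It follows that higher rank lattices in real groups, such as $\SL_n(\Z)$ and uniform lattices in $\SL_n(\R)$ for $n\geq 3$, are not weakly modular, and fail the falsification by fellow traveller property for every generating set. It also follows that lattices in $\SL_n(\K)$, for $n=3$ or $n\geq 5$, are neither Helly nor coarsely injective.
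\end{minipage}
\end{center}

{\let\thefootnote\relax\footnotetext{{\bf Keywords}: lattices, buildings, symmetric spaces, weakly modular graphs, Helly graphs, injective metric spaces, rigidity. {\bf AMS codes}: 20F65, 22E40, 20E42, 53C35, 37A17.}}

\medskip

Weakly modular graphs form a common framework for median, systolic and Helly geometry \cite{CCHO}, and injective metric spaces are the continuous counterpart of Helly graphs \cite{Lan,CCGHO}. Algebraic groups provide many examples of both. Haettel and Huang proved that buildings of type $\widetilde A_n$ have weakly modular $1$-skeleta, and they used these buildings to produce Garside groups \cite{HH}. Haettel showed that most classical groups over local fields act properly and cocompactly on injective spaces, and on Helly graphs when the field is non-Archimedean \cite{Hae}.

In these constructions a lattice inherits its geometry from the ambient group. The known obstructions also rely on a large group of symmetries. Hoda's proof that the $(3,3,3)$ triangle group is not Helly uses its point group \cite{Hod}, and the obstruction disappears in a finite index subgroup. Haettel's proof that $\SL_n(\K)$ is not coarsely injective for $n=3$ or $n\geq5$ concerns the whole locally compact group \cite{Hae}. A lattice has far more actions than the ambient group, starting with all its Cayley graphs.

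Two questions follow. Can a lattice have a non-positively curved model of this kind which does not come from the ambient group? And can a lattice in a real group have a combinatorial one? For instance, it is observed in \cite{HH} that convex bodies give a continuous analogue of a Garside structure for $\mathrm{GL}_n(\R)$, and one may ask whether it can be made discrete. In higher rank, we answer both questions negatively.

The only curvature assumption we need is the following. Given three points of a metric space, let
$$e(x,y,z)=d(x,y)+d(y,z)-d(x,z)$$
denote the \emph{excess} of the detour through $y$.

\begin{defi}
A metric space has the \emph{shortening property} if there is $\kappa\geq0$ such that, whenever $e(x,y,z)>\kappa$, some point $y'$ satisfies $d(y,y')\leq\kappa$ and $e(x,y',z)\leq e(x,y,z)-1$.
\end{defi}

This holds for weakly modular graphs, for injective spaces, and for graphs with the falsification by fellow traveller property of Neumann and Shapiro \cite{NS}, see Proposition~\ref{pro:examples}. It is a coarse relative of Lang's stable intervals \cite{Lan}.

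Throughout the article, $\K$ is either $\R$ or a non-Archimedean local field of characteristic different from $2$, and $G$ is the group of $\K$-points of a connected, simply connected, almost $\K$-simple algebraic group of $\K$-rank $r\geq2$. Complex groups are regarded as real groups. We denote by $X$ the symmetric space or the Bruhat-Tits building of $G$, by $W$ the Weyl group, and by $\mu$ the Cartan projection. An isometric action is \emph{geometric} if it is metrically proper and cobounded. For graphs we also require local finiteness and an action by automorphisms.

\begin{mthm}[Theorem~\ref{thm:rigidity}]\label{A}
Let $\Gamma$ be a lattice in $G$, acting geometrically on a geodesic metric space $M$ with the shortening property, and let $m_0\in M$. Then $\Gamma$ is uniform, and there is a $W$-invariant polyhedral norm such that
$$\sup_{\gamma\in\Gamma}\big|\,d_M(m_0,\gamma m_0)-\|\mu(\gamma)\|\,\big|<\infty.$$
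\end{mthm}

Thus, up to an additive constant, $M$ is the space $X$ with a $G$-invariant Finsler metric. Abels and Margulis proved that coarsely geodesic metrics invariant under all of $G$ are at bounded distance from such a norm, not necessarily polyhedral \cite{AM}. Here the metric is only $\Gamma$-invariant, and some curvature assumption is needed, since one can shorten any given cyclic subgroup by adding a generator. The rank assumption is needed too, since every Cayley graph of a hyperbolic group has the shortening property.

Over the reals, the Finsler metric in Theorem~\ref{A} cannot be approximated so well by a graph metric. This gives the following.

\begin{mthm}[Corollary~\ref{cor:real}]\label{B}
Assume that $\K=\R$. No lattice in $G$ acts geometrically on a weakly modular graph, and no lattice in $G$ has a finite generating set with the falsification by fellow traveller property.
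\end{mthm}

Both properties imply a quadratic isoperimetric inequality, so this was known for $\SL_3(\Z)$ and the other non-uniform lattices of rank $2$, whose Dehn functions are exponential. That argument does not apply to uniform lattices, nor to non-uniform lattices of rank at least $3$, whose Dehn functions are quadratic \cite{LY}. Together with \cite{HH}, our results show that for $n\geq3$ a lattice in $\SL_n(\K)$ is weakly modular exactly when it is uniform and $\K$ is non-Archimedean.

Recall that a group is \emph{coarsely injective} if it acts geometrically on an injective metric space. Helly groups are coarsely injective.

\begin{mthm}[Corollary~\ref{cor:injective}]\label{C}
If some lattice in $G$ is coarsely injective, then $W$ is of type $B_r$ or $D_r$, where $D_3=A_3$. In particular, for $n=3$ or $n\geq5$, no lattice in $\SL_n(\K)$ is coarsely injective or Helly.
\end{mthm}

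For uniform lattices in $\SL_n(\K)$, this confirms an expectation stated in \cite{Hae}. A lattice in an isogenous group, such as $\PGL_n(\K)$, has a finite index subgroup which is the quotient of a lattice of $G$ by a finite group. So Theorems~\ref{B} and~\ref{C} apply to such lattices as well.

\medskip

Let us describe the proof of Theorem~\ref{A}. On a random flat, the metric of $M$ is asymptotic to a norm. The main point is that no element of $\Gamma$ is shorter than this norm predicts. Suppose that one player knows $x$, that another knows $z$, and that both know $y$. The shortening property allows them to find a point almost between $x$ and $z$ by exchanging $O(e(x,y,z)+1)$ bits. On the other hand, in higher rank there are regions of a flat through $x,y,z$ about which a short exchange reveals almost nothing. If a short element existed, we could place it in such a region. This would decrease $d(x,z)$ without the players noticing.

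The bound on what the players can learn is the discrepancy method of communication complexity, as in \cite{BNS}. We feed it with a fourfold correlation estimate, obtained from exponential mixing by a separation of scales in the spirit of \cite{BEG}. The last step of Theorem~\ref{C} follows the idea of \cite{Hod,Hae}. Another precursor is the work of Hughes and Valiunas \cite{HV}. Using geodesic currents, they compared a combinatorial length with the hyperbolic length, and showed that a certain group acting on the product of a hyperbolic plane and a tree is not Helly.

\tableofcontents

\section{Preliminary}

The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{The shortening property}

A connected graph is \emph{weakly modular} if the following holds for every vertex $x$. Let $y_1\neq y_2$ be vertices at distance $n$ from $x$, which are adjacent or have a common neighbour at distance $n+1$ from $x$. Then they have a common neighbour at distance $n-1$ from $x$.

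A graph has the \emph{falsification by fellow traveller property} if, for some $k$, every non-geodesic edge path is $k$-fellow travelled by a shorter path with the same endpoints. A metric space is \emph{injective} if any family of closed balls $B(x_i,r_i)$ with $r_i+r_j\geq d(x_i,x_j)$ has a common point.

By iterating the shortening property, one may lower the excess by any prescribed constant instead of $1$, at the cost of increasing $\kappa$. The property is therefore invariant under \emph{rough isometries}, that is, maps with cobounded image which preserve distances up to an additive constant. In particular, for a graph it is enough to check it on vertices.

\begin{pro}\label{pro:examples}
Weakly modular graphs, graphs with the falsification by fellow traveller property, and injective metric spaces have the shortening property.
\end{pro}

\begin{proof}
Assume that $e(x,y,z)\geq1$.

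In a weakly modular graph, let $h=d(x,\cdot)$ and let $y=y_0,\dots,y_m=z$ be a geodesic. Let $i$ be the first index with $h(y_{i+1})\leq h(y_i)$. For $k=i,\dots,0$ we find a neighbour $u_k$ of $y_k$ such that
$$h(u_k)=h(y_k)-1\quad\text{and}\quad d(u_k,z)\leq d(y_k,z).$$
If $h(y_{i+1})<h(y_i)$, let $u_i=y_{i+1}$. Otherwise let $u_i$ be a common neighbour of $y_i$ and $y_{i+1}$ closer to $x$. Given $u_k$ with $k\geq1$, the vertices $u_k$ and $y_{k-1}$ are distinct neighbours of $y_k$ at level $h(y_k)-1$, and we let $u_{k-1}$ be a common neighbour of them closer to $x$. Then $y'=u_0$ is as required.

With the falsification by fellow traveller property, shorten the concatenation of geodesics from $x$ to $y$ and from $y$ to $z$, and let $y'$ be a vertex of the new path close to $y$.

In an injective space, take $y'$ in $B(x,d(x,y)-\frac12)\cap B(z,d(z,y)-\frac12)\cap B(y,\frac12)$.
\end{proof}

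\subsection{Symmetric spaces and buildings}\label{subsec:X}

We refer to \cite{Mar,Tit79} for the structure theory. Let $d_X$ be the CAT(0) metric of $X$. Fix $o\in X$, a special vertex if $X$ is a building, and let $K$ be its stabilizer. Identify a maximal flat through $o$ with a Euclidean vector space $(\fa,|\cdot|)$ with origin $o$, so that $g\cdot H$ is a point of $X$ for $g\in G$ and $H\in\fa$. The action of $W$ on $\fa$ is realized by elements of $K$.

Let $A$ be the corresponding maximal split torus and $Z$ its centralizer. They act on $\fa$ by cocompact groups of translations. For each $H\in\fa$, choose $a_H\in A$ whose translation vector is at uniformly bounded distance from $H$. We regard a root $\alpha$ as a linear form on $\fa$, normalized so that $a\in A$ acts on the root space by a scalar of absolute value $e^{\alpha(a\cdot o)}$.

Fix a closed Weyl chamber $\fa^+$. Let $\varrho$ be the sum of the positive roots, counted with multiplicity, and let $N^+$ and $N^-$ be the unipotent groups given by the positive and the negative roots. We will often use the following fact.
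\begin{equation}\label{eq:move}
\text{A compact subset of $ZN^{\pm}$ moves the points of $\pm\fa^+$ by a bounded amount.}
\end{equation}

Let $\mu(p,q)\in\fa^+$ be the vector-valued distance from $p$ to $q$. It is $1$-Lipschitz in each variable. Set $\mu(g)=\mu(o,g\cdot o)$ and $\lambda(g)=\lim\mu(g^n)/n$. If $\theta$ is a dominant linear form on $\fa$, then $\theta\mu(p,q)$ satisfies the triangle inequality. If $\|\cdot\|$ is a $W$-invariant norm, then $\|\mu(p,q)\|$ is the associated \emph{Finsler metric}. Let $b:X\to\fa$ be the retraction centred at a chamber at infinity of $\fa$. It satisfies
\begin{equation}\label{eq:retract}
\|b(p)-b(q)\|\leq\|\mu(p,q)\|.
\end{equation}
For symmetric spaces this follows from Kostant's convexity theorem \cite{Kos}. For buildings it holds because $b$ is a type-preserving isometry on each alcove.

Let $B_R=\{g\in G\mid d_X(o,g\cdot o)\leq R\}$. Conjugation by $a_H$ multiplies the Haar measure of $N^+$ by $e^{\varrho(H)}$, up to a bounded factor. This gives the standard estimates, for $H\in\fa^+$ and $q\in X$:
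\begin{align}
\vol\{g\in B_R\mid d_X(g\cdot H,q)\leq R\}&\leq C_R\,e^{-\varrho(H)},\label{eq:volup}\\
\vol\{g\in B_1\mid d_X(g\cdot H,H)\leq 1\}&\geq c\,e^{-\varrho(H)}.\label{eq:vollow}
\end{align}

\begin{lem}\label{lem:morse}
Let $v\in\fa^+\setminus\{0\}$ and $C\geq0$. There is $R$ with the following property. If $q_0=o,q_1,\dots,q_j\in X$ satisfy $|\mu(q_s,q_t)-(t-s)v|\leq C$ for all $s\leq t$, then there is $k\in K$ such that $d_X(q_t,k\cdot tv)\leq R$ for all $t$.
\end{lem}

\begin{proof}
We may assume that $j$ is large. The sequence is a quasigeodesic, and it is uniformly regular with respect to the face of $\fa^+$ whose interior contains $v$. The Morse lemma of Kapovich, Leeb and Porti \cite{KLP} states that such a quasigeodesic, in a symmetric space or a Euclidean building, stays uniformly close to the diamond spanned by its endpoints. This diamond lies in the union of the Weyl chambers with tip $o$ which contain a certain ray $k\cdot\R_+v$. A point $p$ of such a chamber is at distance $|\mu(o,p)-tv|$ from $k\cdot tv$.
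\end{proof}

\subsection{Lattices}

Let $\Gamma$ be a lattice in $G$. Normalize the Haar measure so that $Y=\Gamma\backslash G$ has volume $1$. Embed $G$ in some $\SL_N(\K)$, and for a real function $f$ on $Y$ let
$$\cL(f)=\sup_y|f(y)|+\sup_{y,\ g\neq1}\frac{|f(yg)-f(y)|}{\|g-1\|_\op}.$$
This norm is submultiplicative, and translating $f$ by $g$ multiplies it by at most $\|g\|_\op\|g^{-1}\|_\op$.

\begin{thm}[Exponential mixing]\label{thm:mixing}
There is $\eta\in(0,\frac12)$ such that, for all $f_1,f_2$ and all $g\in G$,
$$\Big|\int_Y f_1(y)f_2(yg)\,dy-\int_Yf_1\int_Yf_2\Big|\leq C\,\|g\|_\op^{-\eta}\,\cL(f_1)\cL(f_2).$$
\end{thm}

Oh \cite{Oh} proves such a bound for $K$-finite vectors, with a factor given by the square roots of the dimensions of their $K$-spans. The version above follows by the usual approximation. Indeed, $f$ is within $\eps\cL(f)$ in $L^2(Y)$ of a vector whose $K$-span has dimension at most $C\eps^{-C}$, obtained by averaging over a congruence subgroup or by truncating the Peter-Weyl expansion. In particular, the action of $G$ on $Y$ is mixing.

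\begin{thm}[{\cite{LMR}}]\label{thm:LMR}
The group $\Gamma$ is finitely generated, and the orbit map $\gamma\mapsto\gamma\cdot o$ is a quasi-isometric embedding.
\end{thm}

The next lemma is due to Abels, Margulis and Soifer \cite{AMS} and Benoist \cite{Ben}. We recall a proof which works over any local field.

\begin{lem}\label{lem:AMS}
There is a finite set $F\subset\Gamma$ such that, for every $\gamma\in\Gamma$, some $f\in F$ satisfies $|\lambda(\gamma f)-\mu(\gamma)|\leq C$.
\end{lem}

\begin{proof}
By \cite{Tit71}, there are absolutely irreducible representations $\pi_1,\dots,\pi_r$ over $\K$ whose highest weights $\chi_i$ are positive multiples of the fundamental weights. We have $\log\|\pi_i(g)\|_\op=\chi_i\mu(g)+O(1)$, and the spectral radius of $\pi_i(g)$ is $e^{\chi_i\lambda(g)}$. Given matrices $M_i$ of norm $1$, the regular functions $f\mapsto\operatorname{tr}(M_i\pi_i(f))$ are non-zero by Burnside's theorem. As $\Gamma$ is Zariski dense, they are all non-zero at some $f\in\Gamma$. By compactness there is a finite set $F$ such that, for every $\gamma$, some $f\in F$ satisfies $|\operatorname{tr}\pi_i(\gamma f)|\geq c\|\pi_i(\gamma)\|_\op$ for all $i$. Then $\chi_i\lambda(\gamma f)=\chi_i\mu(\gamma)+O(1)$ for all $i$.
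\end{proof}

\subsection{The norm of a random flat}

From now on, $\Gamma$ acts geometrically on a geodesic metric space $M$ with base point $m_0$. We endow $\Gamma$ with the pseudometric $d(\gamma,\gamma')=d_M(\gamma m_0,\gamma'm_0)$. By the \v Svarc-Milnor lemma and Theorem~\ref{thm:LMR}, there is $L\geq1$ such that
$$L^{-1}d_X(\gamma\cdot o,\gamma'\cdot o)-L\leq d(\gamma,\gamma')\leq \ell(\gamma\cdot o,\gamma'\cdot o),\qquad\text{where }\ell=L(d_X+1).$$
We extend $d$ to $X$ by setting
$$D(p,q)=\min\Big\{\ell(p,q),\ \inf_{\gamma,\gamma'\in\Gamma}\big(\ell(p,\gamma\cdot o)+d(\gamma,\gamma')+\ell(\gamma'\cdot o,q)\big)\Big\}.$$
This function is continuous, symmetric and $\Gamma$-invariant. It satisfies the triangle inequality, and
$$L^{-1}d_X-L\leq D\leq\ell,\qquad d(\gamma,\gamma')\leq D(\gamma\cdot o,\gamma'\cdot o)\leq d(\gamma,\gamma')+2L.$$
In particular, moving $p$ and $q$ by a bounded amount changes $D(p,q)$ by a bounded amount. For $p,q\in\fa$, define a function on $Y$ by $D_{p,q}(\Gamma g)=D(g\cdot p,g\cdot q)$.

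\begin{pro}\label{pro:norm}
There is a $W$-invariant norm $\|\cdot\|$ on $\fa$ such that
$$\int_Y\big|D_{p,q}-\|q-p\|\big|=o(|q-p|)\qquad\text{as }|q-p|\to\infty.$$
\end{pro}

\begin{proof}
By $A$-invariance of the measure, $\int D_{p,q}=\int D_{0,q-p}+O(1)$. So $H\mapsto\int D_{0,H}$ is subadditive and even up to a constant. It is also $W$-invariant and comparable to $|H|$ for large $H$. Hence $\|H\|=\lim\frac1n\int D_{0,nH}$ is a $W$-invariant norm.

If $H\neq0$ is the translation vector of $a\in A$, then $a$ acts ergodically on $Y$, and Kingman's subadditive ergodic theorem gives $\frac1nD_{0,nH}\to\|H\|$ in $L^1(Y)$. The directions of such vectors are dense in the unit sphere. Since $D$ is coarsely Lipschitz, approximation by finitely many of these directions gives the result.
\end{proof}

Say that a family of random elements $g\in G$ has \emph{bounded density} if the laws of $\Gamma g$ have uniformly bounded densities on $Y$. For such a family, $D(g\cdot p,g\cdot q)=\|q-p\|+o(|q-p|)$ in probability. Moreover, by $A$-invariance of the measure,
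\begin{equation}\label{eq:tight}
\PP\big(d_X(g\cdot p,\Gamma\cdot o)>R\big)\to0\quad\text{as $R\to\infty$, uniformly in $p\in\fa$.}
\end{equation}

\section{A metric with the shortening property has no shortcuts}

In this section and the next two, we assume that $M$ has the shortening property, and $\|\cdot\|$ is the norm of Proposition~\ref{pro:norm}. We fix $\kappa$ such that, for $x,y,z\in\Gamma$,
\begin{equation}\label{eq:short}
e(x,y,z)>\kappa\ \Longrightarrow\ e(x,ys,z)\leq e(x,y,z)-3\ \text{ for some $s\in S$},
\end{equation}
where $S$ is the finite set $\{s\in\Gamma\mid d(1,s)\leq\kappa\}$.

\begin{thm}\label{thm:lower}
There is $C$ such that $\|\mu(\gamma)\|\leq d(1,\gamma)+C$ for all $\gamma\in\Gamma$.
\end{thm}

We will obtain the theorem by comparing Lemma~\ref{lem:transfer} with Lemma~\ref{lem:plant}. The first of these rests on the next two lemmas.

\begin{lem}\label{lem:protocol}
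There is $C_0$ such that, for every integer $m\geq0$, there is a set $P_m\subset\Gamma\times\Gamma$ which is a disjoint union of at most $C_0^{m+1}$ product sets, and which satisfies
$$\{(x,z)\mid e(x,1,z)\leq m\}\subset P_m\subset\{(x,z)\mid e(x,1,z)\leq\kappa(2m+1)\}.$$
\end{lem}

\begin{proof}
Order the set $S$. For $x,y\in\Gamma$, define the \emph{message}
$$\omega(x,y)=\big(\lfloor d(x,ys)-d(x,y)\rfloor\big)_{s\in S}.$$
There are finitely many possible messages. Given $(x,z)$, start from $y_0=1$ and proceed as follows. If $\omega(x,y_i)_s+\omega(z,y_i)_s\leq-3$ for some $s$, move to $y_{i+1}=y_is$ for the first such $s$. Otherwise stop.

Each move lowers $e(x,y_i,z)$ by at least $1$ and at most $2\kappa$. When the procedure stops, the excess is at most $\kappa$ by \eqref{eq:short}. So the set $P_m$ of pairs for which at most $m$ moves are made satisfies both inclusions.

Partition $P_m$ according to the list of all pairs $(\omega(x,y_i),\omega(z,y_i))$ encountered. There are at most $C_0^{m+1}$ such lists, for a suitable $C_0$. A list determines the points $y_i$. Hence producing a given list amounts to one condition on $x$ and one condition on $z$.
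\end{proof}

We now use the assumption $r\geq2$. Choose two distinct simple roots, and let $\alpha$ and $\beta$ be their largest multiples which are roots. Choose one-parameter subgroups $(u^-_s)_{s\in\K}$ and $(u^+_t)_{t\in\K}$ given by lines in the root groups of $-\alpha$ and $\beta$. They commute, because no combination of $-\alpha$ and $\beta$ with positive coefficients is a root. Their matrix entries are polynomials, not all constant. Fix $w\in\fa$ such that
$$\alpha(w)=1\quad\text{and}\quad\beta(w)=-1.$$

\begin{lem}\label{lem:discrepancy}
There are $\sigma\in(0,1)$ and $\tau>0$ with the following property. For $n\geq1$, let $s$ and $t$ be independent and uniformly distributed in $\{|s|\leq e^{\sigma n}\}$ and $\{|t|\leq e^n\}$. Let $f$ be a function on $Y$ with integral zero, and set
$$\Delta_f(y)=\sup_{I,J}\big|\EE\big[\one_I(s)\one_J(t)f(yu^-_su^+_t)\big]\big|,$$
where $I,J$ range over Borel subsets of $\K$. Then $\int_Y\Delta_f\leq Ce^{-3\tau n}\cL(f)$.
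\end{lem}

\begin{proof}
Let $(s',t')$ be an independent copy of $(s,t)$, and let $\psi_{s,s'}(y)=f(yu^-_s)f(yu^-_{s'})$. Two applications of the Cauchy-Schwarz inequality, and the commutation of the two subgroups, give
$$\Delta_f(y)^4\leq\EE\big[\psi_{s,s'}(yu^+_t)\,\psi_{s,s'}(yu^+_{t'})\big].$$
We have $\cL(\psi_{s,s'})\leq Ce^{k\sigma n}\cL(f)^2$ for a constant $k$ independent of $\sigma$. Theorem~\ref{thm:mixing} yields
\begin{align*}
\int_Y\psi_{s,s'}(yu^+_t)\psi_{s,s'}(yu^+_{t'})\,dy&\leq\Big(\int_Y\psi_{s,s'}\Big)^2+C(1+|t-t'|)^{-\eta}e^{2k\sigma n}\cL(f)^4,\\
\Big|\int_Y\psi_{s,s'}\Big|&\leq C(1+|s-s'|)^{-\eta}\cL(f)^2.
\end{align*}
As $2\eta<1$, taking expectations gives
$$\int_Y\Delta_f^4\leq C\big(e^{-2\eta\sigma n}+e^{(2k\sigma-\eta)n}\big)\cL(f)^4.$$
We conclude by H\"older's inequality, with $\sigma=\eta/(2k+2\eta)$ and $\tau=\eta\sigma/6$.
\end{proof}

The next lemma says that a condition imposed on the flat near the point $nw$ cannot force the points $-nH$ and $nH$ to come closer. It is important that $\tau$ does not depend on $H$.

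\begin{lem}\label{lem:transfer}
Let $H\in\fa^+$ and $\delta>0$. Let $\phi_n$ be probability densities on $Y$ with $\cL(\phi_n)\leq e^{\tau n}$ for large $n$, and let $\Omega_n=\{y\in Y\mid D_{-nH,nH}(y)\geq(2\|H\|-\delta)n\}$. Then
$$\liminf_{n\to\infty}\int_{\Omega_n}\phi_n(ya_{nw})\,dy>0.$$
\end{lem}

\begin{proof}
Write $a=a_{nw}$. Let $s,t$ be as in Lemma~\ref{lem:discrepancy}, and let $g$ be independent of them and uniformly distributed in $B_1$. Set
$$\bar u_s^-=au_s^-a^{-1},\qquad \bar u_t^+=au_t^+a^{-1},\qquad h=g\,\bar u_s^-\bar u_t^+.$$
By the choice of $w$, the commuting elements $\bar u^-_s$ and $\bar u^+_t$ stay in compact subsets of $N^-$ and $N^+$ which do not depend on $n$. By \eqref{eq:move}, the points $h\cdot(-nH)$, $h\cdot o$ and $h\cdot nH$ are at bounded distance from, respectively,
$$q_-=g\bar u_t^+\cdot(-nH),\qquad o,\qquad q_+=g\bar u_s^-\cdot nH.$$
For fixed $g$, the point $q_-$ depends only on $t$, and $q_+$ depends only on $s$. Choose $\gamma_\pm\in\Gamma$, as a Borel function of $q_\pm$, so that $\gamma_\pm\cdot o$ is an orbit point nearest to $q_\pm$.

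Let $\eps>0$ and $m=\lfloor\eps n\rfloor$. Let $\mathcal R$ be the event that, for both signs,
$$d_X(\gamma_\pm\cdot o,q_\pm)\leq\eps n,\qquad d(1,\gamma_\pm)\geq(\|H\|-\eps)n,\qquad\text{and}\quad(\gamma_-,\gamma_+)\in P_m.$$
The element $h$ has bounded density. By Proposition~\ref{pro:norm} and \eqref{eq:tight}, we have $d(1,\gamma_\pm)=n\|H\|+o(n)$ and $d(\gamma_-,\gamma_+)=2n\|H\|+o(n)$ in probability. So the first inclusion of Lemma~\ref{lem:protocol} gives $\PP(\mathcal R)\to1$.

On $\mathcal R$, the second inclusion gives $D_{-nH,nH}(\Gamma h)\geq(2\|H\|-C\eps)n-C$, with $C$ independent of $\eps$. We fix $\eps$ so small that $C\eps<\delta$ and $C_0^\eps\leq e^\tau$. Then $\Gamma h\in\Omega_n$ on $\mathcal R$, for large $n$.

For fixed $g$, the set of pairs $(s,t)$ for which $\mathcal R$ holds is a disjoint union of at most $C_0^{m+1}$ product sets. Moreover $ha=ga\,u_s^-u_t^+$, and $ga$ has bounded density. Lemma~\ref{lem:discrepancy}, applied to $f=\phi_n-1$, gives
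$$\big|\EE[\one_{\mathcal R}\,\phi_n(\Gamma ha)]-\PP(\mathcal R)\big|\leq C_0^{m+1}\,\EE[\Delta_f(\Gamma ga)]\leq Ce^{-\tau n}.$$
Therefore $\EE[\one_{\Omega_n}(\Gamma h)\phi_n(\Gamma ha)]\geq1-o(1)$. Since $h$ has bounded density, the lemma follows.
\end{proof}

We now construct a random flat which follows a power of a given element, and which is typical before and after it.

\begin{lem}\label{lem:plant}
Let $\gamma\in\Gamma$ and $\mu_m=\mu(\gamma^m)$. There are a constant $C_\gamma$ and probability densities $\varphi_m$ on $Y$, for $m\geq1$, such that $\cL(\varphi_m)\leq e^{C_\gamma m}$ and the following holds. If $y$ has density $\varphi_m$ and $H_-,H_+\in\fa^+$ tend to infinity, then in probability, and uniformly in $m$,
$$D_{-H_-,\,\mu_m+H_+}(y)\leq\|H_-\|+m\,d(1,\gamma)+\|H_+\|+o(|H_-|+|H_+|).$$
\end{lem}

\begin{proof}
Let $a=a_{\mu_m}$, and write $ka=\gamma^m k'$ with $k\in K$ and with $k'$ in a fixed compact set. Let $\nu^+\in N^+$, $\zeta\in Z$ and $\nu^-\in N^-$ be independent random elements with fixed compactly supported densities, taken smooth if $\K=\R$ and locally constant otherwise. Set
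$$g=k\,\nu^+\zeta\,(a\nu^-a^{-1})=\gamma^m\,k'(a^{-1}\nu^+a)\zeta\,\nu^-a^{-1}.$$
The elements $a\nu^-a^{-1}$ and $a^{-1}\nu^+a$ stay in fixed compact sets. The supremum and the Lipschitz constant of the density of $a\nu^-a^{-1}$ grow at most exponentially in $m$. Multiplication identifies $N^+\times Z\times N^-$ analytically with an open subset of $G$. Hence $\Gamma g$ has a density $\varphi_m$ with $\cL(\varphi_m)\leq e^{C_\gamma m}$.

We bound the three pieces of the path $-H_-,\ 0,\ \mu_m,\ \mu_m+H_+$. The points $g\cdot o$ and $g\cdot\mu_m$ are at bounded distance from $o$ and $\gamma^m\cdot o$. So $D_{0,\mu_m}(\Gamma g)\leq m\,d(1,\gamma)+C$.

By the first expression for $g$ and \eqref{eq:move}, we have $D_{-H_-,0}(\Gamma g)=D_{-H_-,0}(\Gamma k\nu^+\zeta\nu^-)+O(1)$. The element $k\nu^+\zeta\nu^-$ has bounded density, so this equals $\|H_-\|+o(|H_-|)$ in probability.

Finally, the element $k''=k'(a^{-1}\nu^+a)\zeta$ stays in a fixed compact set and is independent of $\nu^-$. Let $(\zeta_1,\nu_1^+)$ be a copy of $(\zeta,\nu^+)$ independent of everything else. By the second expression for $g$ and \eqref{eq:move},
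$$D_{\mu_m,\mu_m+H_+}(\Gamma g)=D_{0,H_+}(\Gamma k''\nu^-\zeta_1\nu_1^+)+O(1).$$
The element $k''\nu^-\zeta_1\nu^+_1$ has bounded density, so this equals $\|H_+\|+o(|H_+|)$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:AMS}, it suffices to prove that $\|\lambda(\gamma)\|\leq d(1,\gamma)$ for every $\gamma$. Suppose that this fails for some $\gamma$, and write $\lambda=\lambda(\gamma)$.

The norm is differentiable almost everywhere. Choose a point of differentiability $H$ in the interior of $\fa^+$, and let $\theta$ be the differential at $H$. We have $\theta(\lambda)\geq\|H\|-\|H-\lambda\|$. So, by taking $H$ close to $\lambda$, we may assume that
$$\xi=\theta(\lambda)-d(1,\gamma)>0.$$
Fix $\eps>0$ with $C_\gamma\eps\leq\tau$. Then fix $R$ so large that $RH+w$ and $RH-w-\eps\lambda$ lie in the interior of $\fa^+$ and that, by differentiability,
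$$\|RH+w\|+\|RH-w-\eps\lambda\|\leq2\|RH\|-\eps\theta(\lambda)+\eps\xi/2.$$
Let $m=\lfloor\eps n\rfloor$ and $\phi_n=\varphi_m$, so that $\cL(\phi_n)\leq e^{\tau n}$ and $\mu_m=\eps n\lambda+o(n)$.

Let $y$ have density $y\mapsto\phi_n(ya_{nw})$. We apply Lemma~\ref{lem:plant} to $ya_{nw}$, with $H_-=n(RH+w)$ and $H_+=n(RH-w)-\mu_m$. In probability, we obtain
\begin{align*}
\tfrac1nD_{-nRH,nRH}(y)&\leq\|RH+w\|+\eps\,d(1,\gamma)+\|RH-w-\eps\lambda\|+o(1)\\
&\leq2\|RH\|-\eps\xi/2+o(1).
\end{align*}
This contradicts Lemma~\ref{lem:transfer}, applied to $RH$ with $\delta=\eps\xi/4$.
\end{proof}

\section{A metric with the shortening property is roughly Finsler}

\begin{thm}\label{thm:rigidity}
The lattice $\Gamma$ is uniform, the norm $\|\cdot\|$ is polyhedral, and $d(1,\gamma)-\|\mu(\gamma)\|$ is bounded on $\Gamma$.
\end{thm}

In view of Theorem~\ref{thm:lower}, this will follow from Lemma~\ref{lem:polyhedral} and Lemma~\ref{lem:upper} below.

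\begin{lem}\label{lem:polyhedral}
The unit ball of $\|\cdot\|$ is a polytope.
\end{lem}

\begin{proof}
Let $x,y,z\in\fa$, and let $e$ be their excess for the norm. We claim that there is $y'\in\fa$ such that
\begin{equation}\label{eq:stable}
\|y'-x\|+\|z-y'\|=\|z-x\|\quad\text{and}\quad\|y'-y\|\leq\kappa e.
\end{equation}
By Proposition~\ref{pro:norm} and \eqref{eq:tight}, there are $g_n\in G$ and $x_n,y_n,z_n\in\Gamma$ with two properties. First, the orbit points of $x_n,y_n,z_n$ are within $o(n)$ of $g_n\cdot nx$, $g_n\cdot ny$, $g_n\cdot nz$. Second, their mutual $d$-distances are $n$ times those of $x,y,z$, up to $o(n)$. Iterating \eqref{eq:short}, we find $y_n'\in\Gamma$ with $e(x_n,y_n',z_n)\leq\kappa$ and $d(y_n,y_n')\leq\kappa en+o(n)$. By Theorem~\ref{thm:lower} and \eqref{eq:retract}, the sequence $\frac1nb(g_n^{-1}y_n'\cdot o)$ is bounded, and its limit points satisfy \eqref{eq:stable}.

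Now let $v$ be an extreme point of the unit ball, and let $F_v$ be the face of the dual ball formed by the $\theta$ with $\theta(v)=1$. Apply the claim to $(-v,tu,v)$, with $u\in\fa$ and $t>0$. Since $v$ is extreme, $y'$ lies on the line $\R v$. Hence
$$t\operatorname{dist}(u,\R v)\leq\kappa\big(\|v+tu\|+\|v-tu\|-2\big).$$
Dividing by $t$ and letting $t\to0$, we get
$$\operatorname{dist}(u,\R v)\leq\kappa\Big(\max_{\theta\in F_v}\theta(u)-\min_{\theta\in F_v}\theta(u)\Big).$$
So, within the hyperplane $\{\theta(v)=1\}$, the convex set $F_v$ has width at least $c$ in every direction, with $c$ independent of $v$. It is therefore a facet, and its area is bounded below independently of $v$. Distinct extreme points give facets with disjoint relative interiors. As the boundary of the dual ball has finite area, there are finitely many extreme points.
\end{proof}

Fix a vertex $v\in\fa^+$ of the unit ball. The linear forms whose maximum on the ball is attained only at $v$ form a non-empty open cone. Since $v\in\fa^+$, replacing such a form by its dominant $W$-conjugate does not decrease its value at $v$, so this conjugate lies in the same cone. The cone thus contains an open set of dominant forms. We choose $\theta$ among them, normalized by $\theta(v)=1$. Writing $H/\|H\|$ as a convex combination of vertices, we see that
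\begin{equation}\label{eq:exposed}
\big|H-\|H\|v\big|\leq C\big(\|H\|-\theta(H)\big)\qquad\text{for all }H\in\fa.
\end{equation}
Let
$$T_n(\eps)=\{\gamma\in\Gamma\mid\theta\mu(\gamma)\geq(1-\eps)n,\ d(1,\gamma)\leq(1+\eps)n\}.$$

\begin{lem}\label{lem:count}
Let $j\geq1$, let $E,F\subset\Gamma$ be finite, and let $C'>0$. Assume that, for every $\eps>0$ and all large $n$, each element of $T_n(\eps)$ is a product, in some order, of at most $(1+2\eps)n/j$ elements of $E$ and at most $C'\eps n$ elements of $F$. Then $|E|\geq e^{j\varrho(v)}$.
\end{lem}

\begin{proof}
Let $g$ be uniformly distributed in $B_1$. By Proposition~\ref{pro:norm} and \eqref{eq:tight}, there is $R$ such that, for large $n$, the point $g\cdot nv$ is within $R$ of $T_n(\eps)\cdot o$ with probability at least $\frac12$. By \eqref{eq:volup}, we deduce that $|T_n(\eps)|\geq ce^{n\varrho(v)}$.

On the other hand, the number of products as in the statement is at most
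$$\max(1,|E|)^{(1+2\eps)n/j}\,e^{\delta(\eps)n+o(n)},$$
where $\delta(\eps)\to0$ as $\eps\to0$. The second factor accounts for the positions and the values of the elements of $F$. Let $n\to\infty$, then $\eps\to0$, and note that $\varrho(v)>0$.
\end{proof}

\begin{lem}\label{lem:upper}
The lattice $\Gamma$ is uniform, and $D(g\cdot o,g\cdot tv)\leq t+C$ for all $g\in G$ and $t\geq0$.
\end{lem}

\begin{proof}
Since $M$ is geodesic and the action is cobounded, there is $C_1$ such that any two elements of $\Gamma$ are joined by a \emph{rough geodesic}, that is, a sequence $\gamma_0,\dots,\gamma_l$ with $|d(\gamma_s,\gamma_t)-(t-s)|\leq C_1$ for $s\leq t$. By Theorem~\ref{thm:lower}, there is $C_2$ such that every rough geodesic satisfies
\begin{equation}\label{eq:nofast}
\theta\mu(\gamma_s^{-1}\gamma_t)\leq\|\mu(\gamma_s^{-1}\gamma_t)\|\leq t-s+C_2.
\end{equation}
Let $E_j$ be the set of endpoints of the rough geodesics $1=\gamma_0,\dots,\gamma_j$ with $\theta\mu(\gamma_j)\geq j-C_2-1$.

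\medskip

We first prove that $|E_j|\geq e^{j\varrho(v)}$. Join $1$ to an element of $T_n(\eps)$ by a rough geodesic $\gamma_0,\dots,\gamma_l$. Let $f(t)=t-\theta\mu(\gamma_t)$ and $f^*(t)=\max_{s\leq t}f(s)$. For $s\leq t$, the triangle inequality and \eqref{eq:nofast} give
$$f(t)-f(s)\geq t-s-\theta\mu(\gamma_s^{-1}\gamma_t)\geq-C_2.$$
So $f\leq f^*\leq f+C_2$. Also $f^*(0)=0$, and $f^*(l)\leq3\eps n$ for large $n$.

Cut $[0,l]$ into blocks of length $j$ and a remainder. The nondecreasing function $f^*$ grows by more than $1$ on at most $3\eps n$ blocks. On any other block $[s,s+j]$, the function $f$ grows by at most $C_2+1$, and hence $\gamma_s^{-1}\gamma_{s+j}\in E_j$. So Lemma~\ref{lem:count} applies, with $F$ the ball of radius $j+C_1$.

\medskip

Next, consider a rough geodesic as in the definition of $E_j$. Using \eqref{eq:nofast} on $[0,s]$ and on $[t,j]$, we get $\theta\mu(\gamma_s^{-1}\gamma_t)\geq t-s-3C_2-1$. Together with \eqref{eq:exposed} and \eqref{eq:nofast}, this gives $|\mu(\gamma_s^{-1}\gamma_t)-(t-s)v|\leq C$. By Lemma~\ref{lem:morse}, there is $k\in K$ such that $d_X(\gamma_t\cdot o,k\cdot tv)\leq R$ for all $t$, where $R$ does not depend on $j$.

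Let $g\in B_1$ satisfy $d_X(g\cdot jv,k\cdot jv)\leq1$. By convexity of $d_X$, we have $d_X(\gamma_t\cdot o,g\cdot tv)\leq R+1$ for all $t$. So there is $C_3$, independent of $j$, such that $g$ belongs to the closed set $Q_j$ of elements of $B_1$ satisfying
$$d_X(g\cdot tv,\Gamma\cdot o)\leq C_3\quad\text{and}\quad D(g\cdot sv,g\cdot tv)\leq t-s+C_3\qquad\text{for all real }0\leq s\leq t\leq j.$$
By \eqref{eq:vollow}, each element of $E_j$ produces in this way a subset of $Q_j$ of volume at least $ce^{-j\varrho(v)}$. These subsets overlap with bounded multiplicity, because a ball of radius $R+1$ contains the orbit points of boundedly many elements of $\Gamma$. Hence $\vol(Q_j)\geq c$ for all $j$. The sets $Q_j$ decrease, so $Q=\bigcap_jQ_j$ has positive volume.

\medskip

Finally, let $g\in G$ and $t\geq0$. By mixing, every neighbourhood of $g$ meets $\Gamma Qa_{sv}$ for large $s$. So there are $g'\in\Gamma Q$ and $s\geq0$ such that $g\cdot o$ and $g\cdot tv$ are at uniformly bounded distance from $g'\cdot sv$ and $g'\cdot(s+t)v$. By the definition of $Q$, we conclude that $d_X(g\cdot o,\Gamma\cdot o)\leq C$ and $D(g\cdot o,g\cdot tv)\leq t+C$.
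\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
It remains to bound $d(1,\gamma)$ from above. Since $W$ is realized in $K$, Lemma~\ref{lem:upper} holds for every vertex of the unit ball. Write $\gamma\cdot o=k\cdot\mu(\gamma)$ with $k\in K$. Write also $\mu(\gamma)=\sum_{i=1}^rt_iv_i$, where the $v_i$ are vertices, $t_i\geq0$ and $\sum t_i=\|\mu(\gamma)\|$. Let $p_i=\sum_{l<i}t_lv_l$. Lemma~\ref{lem:upper}, applied to $ka_{p_i}$, gives $D(k\cdot p_i,k\cdot p_{i+1})\leq t_i+C$. Summing over $i$, we get $d(1,\gamma)\leq\|\mu(\gamma)\|+C$.
\end{proof}

\section{Over the reals, the metric does not come from a graph}

\begin{thm}\label{thm:graph}
If $\K=\R$, then $\Gamma$ does not act geometrically on a graph with the shortening property.
\end{thm}

Assume that $M$ is such a graph, and take $m_0$ to be a vertex. Lemma~\ref{lem:many} and Lemma~\ref{lem:few} below will contradict each other.

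We keep $v$ and $\theta$ as in the previous section. As $\theta$ was chosen in an open cone, we may assume that $q\theta$ is the highest restricted weight of an irreducible real representation $(\pi,V)$ of $G$, for some $q>0$. For a suitable Euclidean norm on $V$, the group $\pi(A)$ consists of symmetric operators and $\log\|\pi(g)\|_\op=q\,\theta\mu(g)$.

We use a variant of the extremal norms of Rota and Strang \cite{RS}. For each vertex $x$ of $M$, define a norm on $V$ by
$$|u|_x=\sup_{\gamma\in\Gamma}e^{-q\,d_M(x,\gamma m_0)}\,|\pi(\gamma)^{-1}u|.$$
The supremum is finite by Theorem~\ref{thm:lower}. We have $|\pi(\gamma)u|_{\gamma x}=|u|_x$ and $|u|_x\leq e^{q\,d_M(x,y)}|u|_y$. So the function
$$\delta(x,y)=\frac1q\log\sup_{u\neq0}\frac{|u|_x}{|u|_y}$$
is $\Gamma$-invariant, satisfies the triangle inequality, and is at most $d_M(x,y)$.

Let $M_0$ be a finite set of representatives for the orbits of vertices, containing $m_0$. For $x,y\in M_0$ and $g\in G$, set
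$$\delta_{xy}(g)=\frac1q\log\sup_{u\neq0}\frac{|\pi(g)u|_x}{|u|_y}.$$
Then $\delta_{xy}(g)=\theta\mu(g)+O(1)$, and $\delta_{xy}(\gamma)=\delta(x,\gamma y)$ for $\gamma\in\Gamma$. Let
$$\Sigma_j^{xy}=\{\gamma\in\Gamma\mid\delta_{xy}(\gamma)=d_M(x,\gamma y)=j\},\qquad\Sigma_j=\bigcup_{x,y\in M_0}\Sigma^{xy}_j.$$

\begin{lem}\label{lem:many}
We have $|\Sigma_j|\geq e^{j\varrho(v)}$ for all $j\geq1$.
\end{lem}

\begin{proof}
Call $d_M-\delta\geq0$ the \emph{defect} of a pair of vertices. There are finitely many orbits of pairs at distance $j$, so their non-zero defects are bounded below by some $c_j>0$.

For $\gamma\in T_n(\eps)$ and large $n$, the pair $(m_0,\gamma m_0)$ has defect at most $3\eps n$. Cut a geodesic from $m_0$ to $\gamma m_0$ into blocks of length $j$ and a remainder. By the triangle inequality for $\delta$, the defects of the blocks add up to at most $3\eps n$. So at most $3\eps n/c_j$ blocks have non-zero defect.

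Write the cut points as $\gamma_ix_i$ with $x_i\in M_0$, the first and last $\gamma_i$ being $1$ and $\gamma$. Then $\gamma$ is the product of the elements $\gamma_i^{-1}\gamma_{i+1}$. They lie in a finite set depending only on $j$, and those coming from blocks of defect zero lie in $\Sigma_j$. We conclude by Lemma~\ref{lem:count}.
\end{proof}

\begin{lem}\label{lem:few}
We have $|\Sigma_j|=o(e^{j\varrho(v)})$ as $j\to\infty$.
\end{lem}

\begin{proof}
Fix $x,y\in M_0$. An element $\gamma\in\Sigma_j^{xy}$ satisfies $\theta\mu(\gamma)\geq j-C$ and $\|\mu(\gamma)\|\leq j+C$. By \eqref{eq:exposed}, we have $|\mu(\gamma)-jv|\leq R$ for some $R$ independent of $j$. For $\eps>0$, let
$$U_j=\{g\in G\mid|\delta_{xy}(g)-j|\leq\eps,\ |\mu(g)-jv|\leq R+1\}.$$
There is a compact neighbourhood $O$ of the identity, independent of $j$, such that $O^{-1}\Sigma_j^{xy}O\subset U_j$. Let $f(\Gamma g)=\sum_{\gamma\in\Gamma}\one_O(\gamma g)$. Unfolding, and then using mixing, we obtain
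$$|\Sigma_j^{xy}|\vol(O)^2\leq\int_{U_j}\int_Yf(z)f(zg)\,dz\,dg=(1+o(1))\vol(O)^2\vol(U_j).$$
It is therefore enough to prove that $\vol(U_j)\leq C\eps e^{j\varrho(v)}$ for large $j$, with $C$ independent of $\eps$.

Identify $\fa$ with the Lie algebra of $A$, and use Cartan coordinates $g=k_1\exp(jv+H)k_2$, with $|H|\leq R+1$. In these coordinates, the Haar measure has density at most $Ce^{j\varrho(v)}$. As $j\to\infty$, the operator $e^{-qj}\pi(\exp jv)$ converges to a non-zero projection $\Pi$, and $\pi(\exp tv)\Pi=e^{qt}\Pi$. Hence $\delta_{xy}(g)-j$ converges, uniformly on compact sets, to a continuous function $\Phi$ satisfying
$$\Phi(k_1,H+tv,k_2)=\Phi(k_1,H,k_2)+t.$$
By Fubini's theorem, the set where $|\Phi|\leq2\eps$ and $|H|\leq R+1$ has measure at most $C\eps$. This gives the required bound.
\end{proof}

\begin{rmk}
Local finiteness cannot be dropped. A uniform lattice in $\mathrm{Sp}_4(\R)$ acts geometrically on an injective space \cite{Hae}. Joining the points at distance at most $1$ produces a graph of infinite valence which is roughly isometric to this space.
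\end{rmk}

\section{Applications}

\subsection{Weakly modular graphs and generating sets}

\begin{cor}\label{cor:real}
Let $\Gamma$ be a lattice in $G$. Assume that $\K=\R$, or that $\Gamma$ is not uniform. Then $\Gamma$ does not act geometrically on a weakly modular graph, and no Cayley graph of $\Gamma$ over a finite generating set has the falsification by fellow traveller property.
\end{cor}

\begin{proof}
Combine Proposition~\ref{pro:examples} with Theorem~\ref{thm:rigidity} and Theorem~\ref{thm:graph}.
\end{proof}

\begin{cor}
Let $n\geq3$. A lattice in $\SL_n(\K)$ acts geometrically on a weakly modular graph if and only if it is uniform and $\K$ is non-Archimedean.
\end{cor}

\begin{proof}
These conditions are necessary by Corollary~\ref{cor:real}. When they hold, the lattice acts geometrically on the $1$-skeleton of a building of type $\widetilde A_{n-1}$, which is weakly modular by \cite{HH}.
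\end{proof}

\subsection{Garside groups}

If a group $\Gamma$ acts freely on a building of type $\widetilde A_n$, preserving types, then $\Gamma\times\Z$ is a weak Garside group \cite{HH}. There is no analogue of finite type for symmetric spaces of higher rank.

\begin{cor}
If $\K=\R$ and $\Gamma$ is a lattice in $G$, then $\Gamma\times\Z$ is not a weak Garside group of finite type.
\end{cor}

\begin{proof}
Suppose that it is. By \cite{HH}, the quotient of its weak Cayley graph by the Garside automorphism is weakly modular. In finite type, a power of this automorphism is given by a central element of infinite order. Since $\Gamma$ has finite centre, a further power is given by $(1,m)$ with $m\neq0$. Then $\Gamma\times\Z/m\Z$, and hence $\Gamma$, acts geometrically on the quotient graph. This contradicts Corollary~\ref{cor:real}.
\end{proof}

\subsection{Injective spaces and Helly graphs}

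\begin{cor}\label{cor:injective}
Let $\Gamma$ be a lattice in $G$ acting geometrically on an injective metric space $M$. Then the norm of Theorem~\ref{thm:rigidity} is linearly isometric to $\ell^\infty_r$, and $W$ is of type $B_r$ or $D_r$. Consequently, if $W$ is of type $A_2$, $A_r$ with $r\geq4$, $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$, then no lattice in $G$ is coarsely injective or Helly.
\end{cor}

\begin{proof}
Injective spaces are geodesic. So, by Proposition~\ref{pro:examples} and Theorem~\ref{thm:rigidity}, the space $M$ is roughly isometric to $X$ with the Finsler metric of $\|\cdot\|$.

Consider finitely many pairwise intersecting balls $B(p_i,r_i)$ of $(\fa,\|\cdot\|)$. Transport the points $np_i$ to $M$, use injectivity, and return to $X$. We get $q_n\in X$ such that $\|\mu(np_i,q_n)\|\leq nr_i+C$ for all $i$. By \eqref{eq:retract}, any limit point of $b(q_n)/n$ lies in all the balls $B(p_i,r_i)$. By compactness, $(\fa,\|\cdot\|)$ is injective. Nachbin's theorem \cite{Nac} then says that its unit ball is a cube in suitable linear coordinates.

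In these coordinates, $W$ is a reflection subgroup of the group of signed permutations, and it acts irreducibly. Such a subgroup is of type $B_r$ or $D_r$. For the last assertion, recall that a Helly group acts geometrically on an injective space \cite{CCGHO}.
\end{proof}

\end{document}
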